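# Percolation and epidemics on arbitrary networks: Universality of the spectral threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study bond percolation and the contact process (the SIS epidemic) on an arbitrary finite network. Mean-field theory places both phase transitions at $1/\Lambda$, where $\Lambda$ is the largest adjacency eigenvalue. The subcritical half of this prediction is classical. The supercritical half can fail in the presence of hubs, as critical percolation on scale-free random graphs shows.

We prove that hubs are the only obstruction. Every graph with maximum degree $\Delta$ has $\Lambda^2\ge\Delta$. If a graph on $n$ vertices has $\Lambda^2\ge4\Delta(\log n)^6$, then both thresholds equal $(1+o(1))/\Lambda$. Above this value, percolation contains a path of length $K$ and the epidemic survives for time $e^K$, where $K$ is of order $\Lambda^2/\Delta$ up to logarithmic factors. No randomness, regularity, expansion or connectivity is assumed. With a higher power of $\log n$ in the hypothesis, the mean-field equations also give the percolation probability and the metastable infection probability of every vertex. As a further consequence, the epidemic threshold of *every* graph with $\Lambda>(\log n)^4$ is within a factor $(\log n)^4$ of $1/\Lambda$.

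## 1 Introduction

How much random damage can a network withstand, and how contagious must a disease be to persist on it? The standard models for these questions are bond percolation with retention probability $p$ and the contact process with infection rate $\lambda$. On scale-free networks both thresholds vanish as the network grows, so one needs to know how they depend on the finite network at hand.

For percolation, this has been worked out one random graph model at a time. Dhara, van der Hofstad and van Leeuwaarden [12] treated the configuration model with degree exponent $\tau\in(2,3)$. They found that the transition is not sharp: every constant multiple of the mean-field value is critical, and the large components form around a few hubs. Related behavior occurs in simple rank-one graphs [4] and in graphs of preferential attachment type [20]. These proofs rely on the specific law of the graph.

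For a general graph, the prevailing prediction is that both thresholds equal $1/\Lambda$. For epidemics this is known as quenched, or $N$-intertwined, mean-field theory [9, 23, 24], which also predicts the infection probability of each vertex. The prediction has been proved as a lower bound on the thresholds [13, 14].

The known converses require structure. For percolation they cover dense graphs (Bollobás, Borgs, Chayes and Riordan [6]), convergent kernels [7], regular graphs of large degree [18], and graphs satisfying expansion and degree conditions [10]. For the contact process, Ganesh, Massoulié and Towsley [14] gave an isoperimetric condition for long survival, which in general does not match $1/\Lambda$. Huang and Durrett [16] matched the exponent of $1/\Lambda$ on power-law random graphs with finite variance. Mean-field approximations on general networks are available over bounded time intervals [15, 22], which does not locate the threshold. To our knowledge, no general converse was known for either model.

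We prove such a converse under a single condition, which excludes hubs of the kind that drive the results of [12]. The contributions are as follows.

**Sharp threshold.** Suppose that the squared transmission weights at each vertex have a small sum. Then both models become supercritical exactly when the spectral radius of the weight matrix crosses one. Our lower bounds on the path length and on the logarithm of the survival time are optimal up to logarithmic factors.

**Supercritical behavior.** The mean-field fixed points describe both models vertex by vertex, and for the epidemic they do so up to exponentially large times. The errors are relative, so the result is informative even when only a vanishing fraction of the network is involved, as happens on scale-free graphs.

**Networks with hubs.** For the contact process, the prediction $1/\Lambda$ remains correct up to a polylogarithmic factor. For percolation, when the network without its hubs is subcritical, the hubs are linked asymptotically independently at explicit rates.

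**Methods.** The Perron vector of a general network can be spread over many scales. A process can then saturate a region where this vector is small, so the Perron weight of the occupied set need not grow. We use a penalized eigenvalue problem to construct a supercritical subnetwork whose eigenvector attains its *maximum* on a set of substantial stationary mass. Reversibility makes a branching process return to this set, and symmetry of the weights bounds the probability that two such processes meet. Many of them can then be run side by side and restarted upon return.

Several ingredients are borrowed. The logarithmic cost of passing from vectors to sets appears in [5]. Block comparisons with branching random walks are used in [8], and the coupling with ghost particles in [2]. Depth-first constructions of long paths are due to [1, 18].

**Organization of the paper.** Section 2 states and discusses the results. Section 3 constructs the return sets. Section 4 proves the threshold results, and Section 5 treats the supercritical regime. The appendix deals with links between hubs.

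## 2 Main results

### 2.1 Model description

A *network* on a set $V$ of $n$ vertices is a symmetric matrix $B=(b_{xy})_{x,y\in V}$ with nonnegative entries and zero diagonal. We write $\rho(B)$ for its largest eigenvalue, which is also its operator norm, and $B_U$ for its restriction to $U\subset V$.

In the *percolated graph* $G(B)$, each edge $xy$ is open independently with probability $1-e^{-b_{xy}}$. Paths in $G(B)$ are always self-avoiding.

In the *contact process*, infected vertices recover at rate one, and an infected $x$ infects $y$ at rate $b_{xy}$. Let $\xi_t^S$ be the infected set at time $t$ when $S$ is initially infected. By self-duality [19],
$$\mathbb P(v\in\xi^V_t)=\mathbb P(\xi_t^{\{v\}}\neq\varnothing).$$

For a graph with adjacency matrix $A$, the usual models correspond to $B=-\log(1-p)A$ and $B=\lambda A$. The framework also includes multigraphs and percolated random graphs with independent edges.

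**Assumption 1 (No hubs).** There are $0<\delta\le(\log n)^{-6}$ and $D\le\sqrt n$ such that
$$\sum_y b_{xy}^2\le\delta\quad\text{and}\quad\sum_yb_{xy}\le D\qquad\text{for all }x\in V.$$

Only the first inequality is a restriction, since it implies the second with $D=\sqrt n$. Put $N=\log(e+D)$, so that $1\le N\le\log n$ for large $n$. Throughout, $\varepsilon\in(0,1/2)$ is fixed, and $c,C$ denote positive constants that do not depend on $n$ or on the network. We abbreviate "with probability tending to one" to whp.

### 2.2 Results for the threshold

**Theorem 1 (Spectral threshold).**

(i) *If $\rho(B)\le1-\varepsilon$, then $G(B)$ contains a path of length $\ell$ with probability at most $n(1-\varepsilon)^\ell$, and $\mathbb P(\xi^V_t\ne\varnothing)\le ne^{-\varepsilon t}$.*

(ii) *There are $c>0$ and $n_0$, depending only on $\varepsilon$, such that the following holds. Suppose that $n\ge n_0$, Assumption 1 holds, and $\rho(B)\ge1+\varepsilon$. Let*
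$$K=\frac{c}{\delta N^4}.\tag{2.1}$$
*Then each of the events*
$$\{G(B)\text{ contains a path of length at least }K\},\qquad\{\xi^V_{e^K}\neq\varnothing\}$$
*has probability at least $1-e^{-K}$.*

Part (i) is the known first-moment bound. In part (ii), $K\ge c(\log n)^2$, so the survival time jumps from logarithmic to superpolynomial.

We measure percolation by paths because component sizes do not detect the transition on general networks. A vertex of large expected degree has a large star-like component even when $\rho(B)<1$.

**Corollary 2 (Sharp threshold on graphs).** *Consider simple graphs on $n\to\infty$ vertices with $\Lambda^2\ge4\Delta(\log n)^6$. If $p,\lambda\le(1-\varepsilon)/\Lambda$, then whp the longest open path and the extinction time of $\xi^V$ are $O(\log n)$. If $p,\lambda\ge(1+\varepsilon)/\Lambda$, then whp they are at least $K$ and $e^K$, respectively, where*
$$K=\frac{c\,\Lambda^2}{\Delta\,\log^4(e\Delta/\Lambda)}.$$

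For dense graphs $K$ is of order $n$. This recovers the percolation threshold of [6] and gives exponential survival of the epidemic above the same value.

**Corollary 3 (Epidemic threshold of an arbitrary graph).** *Consider any simple graphs on $n\to\infty$ vertices with $\Lambda>(\log n)^4$. If $\lambda\le(1-\varepsilon)/\Lambda$, then whp $\xi^V$ dies out in time $O(\log n)$. If $\lambda\ge(\log n)^4/\Lambda$, then whp it survives for time $\exp(c(\log n)^2)$.*

### 2.3 Behavior in the supercritical regime

Let $\theta(B)$ and $q(B)$ be the largest solutions in $[0,1]^V$ of the mean-field equations
$$\theta_x=1-e^{-(B\theta)_x},\qquad q_x=(1-q_x)(Bq)_x.\tag{2.2}$$
The second is the steady-state equation of [23].

**Theorem 4 (Mean-field theory at every vertex).** *For every $\kappa>0$ there are $c,C,n_0$, depending only on $\varepsilon$ and $\kappa$, such that the following holds. Suppose that $n\ge n_0$ and that Assumption 1 holds with $\delta\le(\log n)^{-12}$. Define $K$ by (2.1). Then, for every $v\in V$, every integer $\ell\in[C\log n,K]$ and every $t\in[C\log n,e^K]$,*
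$$(1-\varepsilon)\theta_v((1-\varepsilon)B)-n^{-\kappa}\le\mathbb P(v\text{ starts an open path of length }\ell)\le\theta_v((1+\varepsilon)B)+n^{-\kappa},$$
$$(1-\varepsilon)q_v((1-\varepsilon)B)-n^{-\kappa}\le\mathbb P(v\in\xi_t^V)\le q_v((1+\varepsilon)B)+n^{-\kappa}.$$

The upper bounds are elementary and hold without Assumption 1. By monotonicity, the lower bounds can be applied to any subnetwork that satisfies the hypothesis, such as the network without its hubs. Summing over $v$ gives the expected size of the percolating set and the expected prevalence of the epidemic.

### 2.4 Discussion

**Optimality.** Take disjoint cliques on $d+1$ vertices with $B=2A/d$, so that $\rho(B)=D=2$ and $\delta=4/d$. Paths have length at most $d$. From any state, a clique becomes healthy in unit time with probability at least $e^{-Cd}$, so whp the epidemic ends by time $2e^{Cd}\log n$. Hence (2.1) is optimal up to the factor $N^4$, and a hypothesis at least as strong as $\delta=o(1/\log n)$ is needed for superpolynomial survival.

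**Scale-free networks.** Let $\tau\in(2,3)$ and $w_i=\min\{(n/i)^{1/(\tau-1)},\sqrt n\}$. Join $i$ and $j$ independently with probability $w_iw_j/\sum_lw_l$. Then $\nu_n=\sum w_i^2/\sum w_i$ is of order $n^{(3-\tau)/2}$, and $\Delta\le2\sqrt n$ whp. Chung, Lu and Vu [11] proved that whp $\Lambda=(1+o(1))\nu_n$ if $\tau<5/2$, and $\Lambda=(1+o(1))n^{1/4}$ if $\tau>5/2$.

For $\tau<5/2$, Corollary 2 therefore gives a sharp epidemic threshold at $1/\nu_n$, with survival for time $\exp(n^{5/2-\tau-o(1)})$ above it. For $\tau>5/2$, Corollary 3 gives the threshold $n^{-1/4+o(1)}$. This is the dichotomy predicted by Castellano and Pastor-Satorras [9].

**The role of hubs.** In the rank-one network $b_{xy}=pw_xw_y/\sum_lw_l$, the squared entries of row $x$ sum to at most $(p\nu_n)^2w_x^2/\sum_lw_l^2$. At $p\asymp1/\nu_n$, Assumption 1 thus asks that no vertex carry a noticeable share of the second moment. In [12], the largest degrees each carry a positive share. In this opposite case, the mechanism of hub connectivity found there extends to general networks.

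**Proposition 5 (Links between hubs).** *Consider networks with $\rho(B)=O(1)$. Let $\delta_n\to0$, $H=\{x:\sum_yb_{xy}^2>\delta_n\}$ and $U=V\setminus H$. Suppose that $\rho(B_U)\le1-\varepsilon$. Then whp all open paths have length $O((|H|+1)\log n)$.*

*Moreover, call two vertices of $H$ linked if an open path with interior in $U$ joins them, and put*
$$R=B_H+B_{HU}(I-B_U)^{-1}B_{UH}.$$
*For any set $\mathcal S$ of boundedly many pairs of distinct vertices of $H$,*
$$\mathbb P(\text{no pair in }\mathcal S\text{ is linked})=\exp\Big(-\sum_{xy\in\mathcal S}R_{xy}\Big)+o(1).$$

The first term of $R$ corresponds to the direct links of [12]. The second includes the two-step links of [4].

**Open problems.**

*Open Problem 1.* Can the factor $N^4$ be removed from (2.1)? Is $\Lambda^2\gg\Delta\log n$ enough for a sharp threshold?

*Open Problem 2.* Theorem 4 identifies expectations. Under which further conditions on the network are the size of the percolating set and the prevalence concentrated?

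## 3 Properties of supercritical networks

In Sections 3 and 4, Assumption 1 holds and $n$ is large. We put $\gamma=\varepsilon/8$.

### 3.1 An eigenvector with a flat top

**Proposition 6.** *There is a constant $c\in(0,1)$ such that the following holds with $\beta=c/N$. If $\rho(B)\ge1+4\gamma$, then there are $U\subset V$, $g:U\to(0,1]$ and a matrix $0\le M\le B_U$, not necessarily symmetric, such that:*

(a) *$Mg=(1+\gamma)g$;*

(b) *the Markov kernel $M_{xy}g_y/((1+\gamma)g_x)$ is reversible for a probability measure $\pi$ with $\pi(g=1)\ge\beta$;*

(c) *$M^i(x,y)\le C\delta(1+\gamma)^i$ for all $i\ge1$ and $x,y\in U$.*

*Proof.* Delete the entries of $B$ that exceed $\delta/\gamma$. The deleted matrix has row sums, and hence norm, at most $\gamma$. After scaling down, we may assume that $\rho:=\rho(B)=1+3\gamma$ and $b_{xy}\le\delta/\gamma$. For $t>0$, define
$$z(t)=\max_{0\neq g\in[0,1]^V}\frac{\langle g,Bg\rangle-t\|g\|_1}{\|g\|_2^2}.$$
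The maximum is attained, because rescaling $g$ to have maximum one does not decrease the quotient. The function $z$ is non-increasing, and $z(t)\le\rho-t$.

*Step 1: a lower bound on $z$.* Let $f\ge0$ be a unit Perron vector, and put $Q=8(e+D)/\gamma$ and $r=\lceil8/\gamma\rceil$. The pairs $x,y$ whose $f$-values differ by a factor larger than $Q$ contribute at most $2D/Q\le\gamma/4$ to $\langle f,Bf\rangle$.

Partition the support of $f$ by cutting the values of $\log_Qf$ into intervals of length $r$, with a uniformly random shift. Each remaining pair is separated with probability at most $1/r$. So, for some shift, the pairs inside the parts contribute at least $\rho-\gamma/4-\rho/r\ge\rho-\gamma/2$. The restriction of $f$ to some part therefore has Rayleigh quotient at least $\rho-\gamma/2$.

Rescaled to have maximum one, this restriction is a vector $g$ with $\|g\|_1\le Q^r\|g\|_2^2$. Thus
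$$z(t_0)\ge1+2\gamma\qquad\text{for }t_0=\gamma Q^{-r}/2\ge e^{-CN}.$$

*Step 2: choosing the penalty.* Within $CN$ doublings of $t_0$, the function $z$ falls below $1+\gamma$. Hence there is $t$ with $z:=z(t)\ge1+\gamma$ and $z(t)-z(2t)\ge c/N$. Let $g$ be a maximizer for this $t$. Using $g$ as a test vector for $z(2t)$ gives
$$t\|g\|_1\ge\frac cN\|g\|_2^2.\tag{3.1}$$

The vector $g$ also maximizes $\langle g,Bg\rangle-z\|g\|_2^2-t\|g\|_1$ on $[0,1]^V$, with value zero. Therefore $(Bg)_x\ge zg_x+t/2$ when $g_x>0$, with equality when $0<g_x<1$. It follows that
$$\sum_{x:g_x=1}(Bg)_x\ge\sum_xg_x\big((Bg)_x-zg_x-t/2\big)=\frac t2\|g\|_1.\tag{3.2}$$

*Step 3: thinning.* On $U=\{g>0\}$, set
$$\alpha_x=\frac{(1+\gamma)g_x}{(Bg)_x}\le1,\qquad M_{xy}=\alpha_xb_{xy},\qquad\pi_x=\frac{g_x(Bg)_x}{\langle g,Bg\rangle}.$$
Property (a) and reversibility are immediate. The bound in (b) follows from (3.1), (3.2) and $\rho\le2$.

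For (c), regard $\alpha$ as a diagonal matrix. The symmetric nonnegative matrix $S=\alpha^{1/2}B_U\alpha^{1/2}$ has the positive eigenvector $\alpha^{-1/2}g$, so its norm is $1+\gamma$. For $i\ge2$,
$$M^i=\alpha B_U\alpha^{1/2}S^{i-2}\alpha^{1/2}B_U.$$
The rows and columns of $B$ have Euclidean norm at most $\sqrt\delta$. Hence every entry of $M^i$ is at most $\delta(1+\gamma)^{i-2}$. For $i=1$, use $b_{xy}\le\delta/\gamma$. ∎

### 3.2 Branching processes

We treat both models at once by using a time step $h\in\{1,\frac12,\frac13,\dots\}$. Percolation corresponds to $h=1$ and the contact process to $h\to0$. All constants are independent of $h$.

For $0\le M\le B$, let $P=(1-h)I+hM$. The branching process $\mathrm{BP}(M)$ started at $x_0$ lives on the tree of finite sequences $(x_0,\dots,x_j)$. The edge leading to such a node is open with probability $P(x_{j-1},x_j)$, independently of the other edges. A node joined to the root by open edges is a *particle*, located at $x_j$ at time $jh$. It is a *continuation* if $x_j=x_{j-1}$ and a *birth* otherwise.

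The root or a birth, together with its successive continuations, forms an *individual*. Its lifetime is $h$ times a geometric variable of mean $1/h$. Thus an individual at $x$ has on average $M_{xy}$ births at $y$.

**Lemma 7 (Exponential moments).** *Let $\varphi,\psi\ge0$ and $\eta\in(0,1]$. Let $X_j$ be the sum of $\varphi$ over the births in the first $j$ steps, plus the sum of $\psi$ over the particles at step $j$. Define*
$$\mu_0=\psi,\qquad\mu_{j+1}=(1-h+h\eta)\mu_j+h(1+\eta)M(\varphi+\mu_j).$$
*If $s>0$ and $s(\varphi+\mu_j)\le\eta$ for all $j<J$, then $\log\mathbb E_xe^{sX_J}\le s\mu_J(x)$.*

*Proof.* The functions $f_j(x)=\log\mathbb E_xe^{sX_j}$ satisfy $f_0=s\psi$ and
$$f_{j+1}(x)=\log\big(h+(1-h)e^{f_j(x)}\big)+\sum_y\log\big(1+hM_{xy}(e^{s\varphi_y+f_j(y)}-1)\big).$$
For $0\le u\le\eta$, we have $e^u-1\le(1+\eta)u$ and
$$\log(h+(1-h)e^u)\le u-h(1-e^{-u})\le(1-h+h\eta)u.$$
The claim follows by induction. ∎

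### 3.3 Return sets

Let $T$ be the least even integer for which $\Gamma:=(1+h\gamma)^{T/h}\ge12/\beta$, and put $J=T/h$. Since $1+\gamma\le(1+h\gamma)^{1/h}\le e^\gamma$,
$$\Gamma\le CN,\qquad\log\Gamma\le T\le C\log(eN),\qquad T^4\le CN.\tag{3.3}$$

Let $(U,g,M)$ be as in Proposition 6. Binomial expansion and (c) give
$$(P^jM^i)(x,y)\le C\delta(1+h\gamma)^j\qquad(j\ge0,\ i=1,2).\tag{3.4}$$

The kernel $\hat P(x,y)=P(x,y)g_y/((1+h\gamma)g_x)$ is Markov and reversible for $\pi$. At each step the corresponding chain jumps to a different vertex with a probability that is at most $2h$ and does not depend on its position. Let $\nu_x(y)$ be the expected number of jumps into $y$ during $J$ steps from $x$. By (3.4),
$$\nu_x(y)=\frac{g_y}{g_x}\sum_{j<J}\frac{h(P^jM)(x,y)}{(1+h\gamma)^{j+1}}\le C\delta T\,\frac{g_y}{g_x},\qquad\sum_y\nu_x(y)\le2T.\tag{3.5}$$

**Proposition 8 (Return sets).** *There is a set $W^*\subset V$ such that $V_0=V\setminus W^*$ satisfies $\rho(B_{V_0})<1+\varepsilon/2$. It is a disjoint union of nonempty sets $W$, each equipped with a triple $(U,g,M)$ as in Proposition 6, such that*
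$$g_w=1\quad\text{and}\quad\hat P^J(w,W)\ge\beta/2\qquad\text{for all }w\in W.\tag{3.6}$$

*Proof.* Start with $V_0=V$. While $\rho(B_{V_0})\ge1+\varepsilon/2$, apply Proposition 6 to $B_{V_0}$ and put $W=\{g=1\}$. Since $J$ is even,
$$\langle\mathbf 1_W,\hat P^J\mathbf 1_W\rangle_\pi=\|\hat P^{J/2}\mathbf 1_W\|_\pi^2\ge\pi(W)^2\ge\beta\pi(W).$$
Remove from $W$, one at a time, vertices $w$ with $\hat P^J(w,W)<\beta/2$. By reversibility, each removal lowers the left side by less than $\beta\pi_w$. Hence a nonempty set satisfying (3.6) remains. Delete this set from $V_0$ and repeat. ∎

For $w\in W^*$, the symbols $W,g,M,\nu_w$ refer to the part that contains $w$. By (3.5), $\nu_w(y)\le C\delta T$ for all $y$.

## 4 The threshold

### 4.1 The exploration process

It suffices to prove the lower bounds for the following two models.

- **(P)** Here $h=1$, and each edge $xy$ is open independently with probability $b_{xy}$. The *bond* from $x$ to $y$ is this edge, at whatever time it is used.
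- **(C)** This is oriented percolation on $V\times h\mathbb Z_{\ge0}$. Independently, the bond $(x,t)\to(x,t+h)$ is open with probability $1-h$, and for $y\neq x$ the bond $(x,t)\to(y,t+h)$ is open with probability $hb_{xy}$.

Indeed, $1-e^{-b_{xy}}\ge(1-\sqrt\delta)b_{xy}$. So $G(B)$ contains model (P) for the network $(1-\sqrt\delta)B$, and this factor can be absorbed into $\varepsilon$.

In model (C), the set reached at time $t$ is a finite Markov chain with transition matrix $I+h\mathcal L+O_B(h^2)$, where $\mathcal L$ generates the contact process. So bounds that are uniform in $h$ pass to the contact process.

**Algorithm 1 (Exploration avoiding a set $F$).** Given a starting vertex, a starting time and a matrix $M\le B$, generate $\mathrm{BP}(M)$ one tree edge at a time.

- (S0) The root is *real*.
- (S1) A child of a real particle is real if it is a continuation, or if it is born at a vertex outside $F$ that no earlier particle of this exploration has occupied. All other particles are ghosts.
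- (S2) If a tree edge would produce a real particle, read its state from the corresponding bond of the model. In the case of a birth, thin it by an independent coin with success probability $M_{xy}/b_{xy}$. Sample all other tree edges from independent auxiliary randomness.

The *trace* of the exploration is the set of vertices occupied by its particles, including ghosts.

Provided that no bond has been read before, the generated tree has exactly the law of $\mathrm{BP}(M)$. Real particles are reached by open paths of the model, and distinct real individuals occupy distinct vertices.

### 4.2 One colony

A *seed* is a vertex $w\in W^*$ together with a starting time. Its *colony* is the exploration of Algorithm 1, with the matrix $M$ belonging to $w$, run for $J$ steps. The real particles in $W$ at the final step are the seeds that it produces. We call $F$ *light* if $\nu_w(F)\le\beta/8$ for every $w\in W^*$.

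For a sufficiently large constant $C_0$, put
$$a=C_0\delta\Gamma T^2,\qquad d=\lceil C_0\Gamma T^2\rceil,\qquad k=\Big\lfloor\frac\beta{128a}\Big\rfloor,\qquad\sigma=\frac1{2d}.\tag{4.1}$$

**Lemma 9 (Colonies are small and productive).**

(i) *Let $w'\in W^*$, and let $X$ be the sum of $\nu_{w'}$ over the births of any colony. Then $\max_y\nu_{w'}(y)\le a$ and $\mathbb Ee^{X/(aT)}\le e^{1/T}$.*

(ii) *If $F$ is light, then the number $Z$ of seeds produced by a colony avoiding $F$ satisfies $\mathbb E\min\{Z,d\}\ge2$.*

*Proof.* (i) Apply Lemma 7 with $\eta=1/T$, $\varphi=\nu_{w'}$ and $\psi=0$. Let $P_\eta=(1-h+h\eta)I+h(1+\eta)M$. As in (3.4), for $j\le J$ the entries of $P_\eta^jM$ are at most
$$C\delta(1+h\gamma+3h\eta)^j\le Ce^3\delta\Gamma.$$
Since $\mu_j=h(1+\eta)\sum_{i<j}P_\eta^iM\varphi$, the bounds (3.5) give $\varphi+\mu_j\le C\delta\Gamma T^2\le a$. Take $s=1/(aT)$.

(ii) Let the colony start at $w$. A line $w=x_0,\dots,x_J$ of the tree that ends in $W$ is open with probability $\Gamma\prod_j\hat P(x_j,x_{j+1})$, because $g=1$ at both ends. An open line is real unless one of the following happens:

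1. it has a birth in $F$;
2. it has a birth at a vertex that it occupied earlier;
3. a birth off the line occurs at the location of one of its births.

Sample the line from the chain $\hat P$, declare it open, and sample the rest of the tree independently. The first event has probability at most $\nu_w(F)\le\beta/8$. The second has probability at most $C\delta T^2$, by applying (3.5) with $y=x$ at the start and after each jump.

For the third event, suppose that the line has $r$ births. Particles off the line descend from extra births at its $J$ steps, or from at most $r$ continuations. By (3.4), the expected number of their births at a given vertex is at most $C\delta\Gamma T(hJ+r)$. Since $\mathbb Er^2\le CT^2$, the third event has probability at most $C\delta\Gamma T^3$.

By (3.3) and Assumption 1, the last two probabilities sum to at most $\beta/8$. Now (3.6) yields
$$\mathbb EZ\ge\Gamma(\beta/2-\beta/4)\ge3.$$

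It remains to truncate. We have $Z\le Y$, where $Y$ is the sum of $g$ over the particles at step $J$. Apply Lemma 7 with $\varphi=0$, $\psi=g$ and $\eta=1/T$. Then $\mu_j=P_\eta^jg\le e^3\Gamma$, so $\mathbb Ee^{sY}\le e$ for $s=1/(e^3\Gamma T)$. By (3.3), if $C_0$ is large, then
$$\mathbb E(Y-d)_+\le s^{-1}e^{1-sd}\le1.\qquad∎$$

### 4.3 Many colonies

By (3.3) and (4.1), we can choose the constant in $K=c/(\delta N^4)$ so that
$$6K\le\min\Big\{\frac{\sigma k}4,\ \frac\beta{64aT}\Big\}.\tag{4.2}$$
Assumption 1 gives $K\ge c\delta^{-1/3}\ge c(\log n)^2$. In particular, $n\le e^K$ and $k\le e^{K/2}$.

**Proposition 10 (Seeds sustain the process).** *Suppose that we are given $r$ seeds, with $1\le r\le k$, at distinct vertices of a set $S_0$ satisfying*
$$\nu_w(S_0)\le\beta/16\qquad\text{for all }w\in W^*.\tag{4.3}$$
*Suppose that bonds have so far been read only from vertices of $S_0$ that are not seeds. Then, with conditional probability at least $1-e^{-\sigma r}-e^{-2K}$, one of the seeds starts an open path that*

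- *in model (P), has length at least $K$ and otherwise avoids $S_0$;*
- *in model (C), reaches time $\lceil e^K\rceil$.*

*Proof.* We keep a list of waiting seeds. At each stage we remove one seed, launch its colony, and add $\min\{Z,d\}$ of the seeds it produces. The colony avoids the set $F$ formed by $S_0$ and the traces of the preceding $2k$ colonies (or all of them, if there are fewer).

In model (P), we always launch a most recently added seed, and we stop after $k$ launches. In model (C), we always launch a seed with the earliest time, discard seeds when the list exceeds $k$, and stop after $k(\lceil e^K\rceil+2)$ launches. In both cases there are at most $e^{2K}$ launches.

*No bond is read twice.* In model (P) this holds because $F$ contains all earlier traces and the seeds have not been expanded.

In model (C), launch times are non-decreasing, and new seeds start exactly $T$ later than their parent. So each half-open time interval of length $T$ contains at most $k$ launches. When a colony is launched at time $t$, the set $F$ therefore contains the traces of all earlier colonies launched in $[t-T,t]$. Older colonies read only bonds before time $t$. Moreover, $F$ contains all waiting seeds, so these stay at distinct vertices and their future bonds stay unread.

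*The avoided sets are light.* Conditionally on the past, each colony is a branching process. Fix a stage and $w\in W^*$. The roots of the preceding $2k$ colonies have $\nu_w$-mass at most $2ka\le\beta/64$. By Lemma 9(i) and (4.2), their births have total $\nu_w$-mass above $\beta/32$ with probability at most
$$\exp\Big(-\frac{\beta/32-2ka}{aT}\Big)\le e^{-6K}.$$
Together with (4.3), this shows that all avoided sets are light, except with probability $ne^{2K}e^{-6K}\le e^{-3K}$. We stop the procedure if an avoided set is not light or the list is empty.

*The list does not empty.* Until we stop, Lemma 9(ii) and the bound $e^{-u}\le1-3u/4$ on $[0,1/2]$ give
$$\mathbb E\big[e^{-\sigma(\min\{Z,d\}-1)}\mid\text{past}\big]\le e^\sigma(1-3\sigma/2)\le e^{-\sigma/2}.\tag{4.4}$$
Let $Y_i$ be the length of the list after $i$ launches.

In model (C), discarding seeds increases $e^{-\sigma Y_i}$ by at most $e^{-\sigma k}$ per stage. By (4.4), the list becomes empty with probability at most $e^{-\sigma r}+e^{2K-\sigma k}$. If all launches take place, then one of them occurs after time $\lceil e^K\rceil$, as required.

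In model (P), the stopped process $e^{-\sigma Y_i+\sigma i/2}$ is a supermartingale. So the list becomes empty with probability at most $e^{-\sigma r}$. The probability of completing $k$ launches with $Y_k\le r+k/4$ is at most $e^{-\sigma k/4}$.

Because the most recent seed is always launched, the waiting seeds other than the initial ones have their parents on a single ancestral line, with at most $d$ per parent. If $Y_k>r+k/4$, this line passes through at least $k/(4d)\ge K$ colonies. Its real particles form the required path.

In both models, the error terms other than $e^{-\sigma r}$ sum to at most $e^{-2K}$ by (4.2). ∎

### 4.4 Proofs of the threshold results

*Proof of Theorem 1.* For (i), the expected number of open paths of length $\ell$ is at most $\langle\mathbf 1,B^\ell\mathbf 1\rangle$. Also, $\mathbb E|\xi_t^V|\le\langle\mathbf 1,e^{t(B-I)}\mathbf 1\rangle$. Both bounds follow.

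For (ii), the set $W^*$ is nonempty. Take one of its parts $W$, and $w\in W$. The chain $\hat P$ makes no jump in $J$ steps with probability at most $1/\Gamma\le\beta/12$. So (3.6) implies $\nu_w(W)\ge\beta/4$, and Lemma 9(i) gives $|W|\ge\beta/(4a)\ge k$.

Let $S_0$ consist of $k$ vertices of $W$, all of them seeds at time zero. Then (4.3) holds, since $ka\le\beta/16$. Proposition 10 applies with failure probability at most $e^{-\sigma k}+e^{-2K}\le e^{-K}$. ∎

*Proof of Corollary 2.* Since $\Lambda\le\Delta$, we have $\Lambda\ge\Lambda^2/\Delta\to\infty$. Thus $-\log(1-p)\sim p$ for $p\le1/\Lambda$, and Theorem 1(i) gives the first claim. For the second, use monotonicity and Theorem 1(ii) with $B=(1+\varepsilon)A/\Lambda$, $\delta=4\Delta/\Lambda^2$ and $D=2\Delta/\Lambda$. ∎

*Proof of Corollary 3.* The first claim is Theorem 1(i). For the second, we may take $\lambda=(\log n)^4/\Lambda<1$. If $\Lambda^2\ge4\Delta(\log n)^6$, apply Corollary 2.

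Otherwise $\lambda^2\Delta\ge(\log n)^2/4$, and we use the star estimate of [3], in the form of [21, Lemma 3.1]. It states that there is an absolute $c>0$ with the following property. If $\lambda<1$ and $\lambda^2\Delta\ge1/c$, then the process on a fully infected star with $\Delta$ leaves survives for time $e^{c\lambda^2\Delta}$ with probability at least $1-e^{-c\lambda^2\Delta}$. Apply this at a vertex of maximum degree. ∎

## 5 Supercritical behavior

In this section we prove Theorem 4. Constants may now also depend on $\kappa$.

### 5.1 Upper bounds

Let $f$ be either $\theta((1+\varepsilon)B)$ or $q((1+\varepsilon)B)$, and let $E=\operatorname{diag}(1-f)$. We claim that
$$\|E^{1/2}BE^{1/2}\|\le(1+\varepsilon)^{-1}.\tag{5.1}$$
On each connected component of the network, $f$ is either positive or identically zero. In the first case, (2.2) gives $(1+\varepsilon)EBf\le f$, which bounds the spectral radius of $EB$. In the second case, $(1+\varepsilon)B$ has spectral radius at most one on the component. Otherwise a small multiple of its Perron vector would be a positive subsolution of the fixed-point equation. This proves (5.1).

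For percolation, let $u_\ell(x)$ be the probability that $x$ starts an open path of length $\ell$. By Harris' inequality and convexity,
$$1-u_{\ell+1}(x)\ge\prod_y\big(1-(1-e^{-b_{xy}})u_\ell(y)\big)\ge e^{-(Bu_\ell)_x}.$$
Bounding $1-e^{-z}$ by its tangent at $z=(1+\varepsilon)(Bf)_x$ gives $(u_{\ell+1}-f)_+\le EB(u_\ell-f)_+$. Since $u_0-f=E\mathbf 1$, it follows from (5.1) that $u_\ell\le f+\sqrt n(1+\varepsilon)^{-\ell}$.

For the contact process, let $u_t(x)=\mathbb P(x\in\xi_t^V)$. Positive correlations [19] give $u'\le-u+(1-u)Bu$. Hence $w=(u-f)_+$ satisfies $w'\le(EB-I)w$ almost everywhere, with $w_0=E\mathbf 1$. By (5.1), $u_t\le f+\sqrt n\,e^{-\varepsilon t/(1+\varepsilon)}$. Both upper bounds follow.

### 5.2 Reaching the return set

From now on, $\delta\le(\log n)^{-12}$. To obtain the lower bounds, we explore from $v$ until enough seeds have been found.

Consider the branching process from $v$ whose matrix has entries $(1-\varepsilon)b_{xy}$ for $y\in V_0$ and $b_{xy}$ for $y\in W^*$. A birth in $W^*$ is called a *hit*. If $v\in W^*$, the root is a hit too. Color each hit independently red with probability $\varepsilon$ and blue otherwise. Red hits have no children; they will serve as seeds. Apart from the coloring of the root, deleting the red hits leaves $\mathrm{BP}((1-\varepsilon)B)$.

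Let $\mathcal E_j$ be the event that there are at least $j$ hits. Put $m=\lceil C_1/\sigma\rceil$, where the constant $C_1$ is so large that
$$e^{-\sigma\varepsilon m/2}\le\varepsilon/2,\qquad e^{-\varepsilon m/8}\le\varepsilon^2\sigma/8.\tag{5.2}$$
Then $m$ and $1/\sigma$ are at most $(\log n)^{1+o(1)}$, and $m\le k$.

Fix $j\le m$. Run Algorithm 1 for this process, with $F=\varnothing$ and in lexicographic depth-first order, until the $j$th hit has been found and colored. Call the outcome *good* if these $j$ hits are real and the trace $S_0$ satisfies (4.3).

**Lemma 11.** *Uniformly in $v$ and $j\le m$,*
$$\mathbb P(\mathcal E_j\text{ occurs and the outcome is not good})\le o(\sigma)\,\mathbb P(\mathcal E_1)+n^{-\kappa-1}.$$

*Proof.* Let $M_0(x,y)=(1-\varepsilon)b_{xy}\mathbf 1_{\{y\in V_0\}}$. By Proposition 8 and Cauchy–Schwarz, for $\varphi\ge0$,
$$(M_0^i\varphi)(x)\le\sqrt\delta\,(1-\varepsilon/2)^{i-1}\|\varphi\|_2\qquad(i\ge1).\tag{5.3}$$
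The *cluster* of the root or of a blue hit consists of that particle and its descendants that are reached without a further hit. It is a copy of $\mathrm{BP}(M_0)$, and it is almost surely finite by (5.3). In particular, the exploration terminates.

Let $\omega_i$ be the union of the ancestral lines of the first $i$ hits, and let $Y_i$ be its set of locations. We call $\omega_i\setminus\omega_{i-1}$ the $i$th *segment*, where $\omega_0=\varnothing$. Apart from its final hit, a segment lies in a single cluster.

*Step 1: segments are short.* Let $L_0=\lceil C_2\log n\rceil$. By (5.3), a cluster has on average at most $\sqrt n(1-\varepsilon/2)^{i-1}$ individuals of generation $i$. Requiring them to be present at least $4L_0$ time units after the start of the cluster multiplies this mean by at most the probability that $i+1$ independent lifetimes sum to at least $4L_0$.

A lifetime $\zeta$ has $\mathbb Ee^{\zeta/2}=h/(e^{-h/2}-1+h)\le2$. So, for $i<L_0$, that probability is at most $e^{-L_0}$. At most $m$ clusters are explored. Hence, if $C_2$ is large, then except with probability $n^{-\kappa-1}$ every segment has at most $L_0$ births and $4L_0/h$ steps.

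We call $\omega_i$ *short* if its segments satisfy these bounds. In that case,
$$h|\omega_i|+\#\{\text{individuals in }\omega_i\}\le L:=7mL_0\le(\log n)^{2+o(1)}.\tag{5.4}$$
Below we only count outcomes in which the relevant trees are short.

*Step 2: a segment rarely revisits a vertex of $V_0$.* Let $\chi(x)$ be the probability that an unexplored, non-red particle at $x$ has a hit among its descendants. Given its first node, a segment is the leftmost line to a hit in a tree conditioned to contain one. It is therefore a Markov chain. A step from $x$ to $y$ that is not a hit has probability at most
$$\big((1-h)I+hM_0\big)(x,y)\,\chi(y)/\chi(x).$$
The factors $\chi$ cancel around a loop. So the probability of returning to $x\in V_0$ by a birth is at most $\sum_{i\ge1}M_0^i(x,x)\le C\sqrt\delta$. Summing over individuals and segments gives a total probability of at most $CL\sqrt\delta\,\mathbb P(\mathcal E_1)$.

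*Step 3: a segment rarely has a birth on earlier segments.* Condition on the exploration up to hit $i\ge1$, with $\omega_i$ short. The unexamined tree edges are still independent. Consider the births in $Y_i$ that can be reached from $\omega_i$ through these edges without an intermediate hit. We have $|Y_i|\le L$ and $\|B\mathbf 1_{Y_i}\|_2\le L\sqrt\delta$. By (5.3) and (5.4), the expected number of such births is at most
$$L\max_x\sum_{l\ge0}(M_0^lB\mathbf 1_{Y_i})(x)\le L\big(\sqrt{\delta L}+C\delta L\big)\le CL^{3/2}\sqrt\delta.$$
Summing over $i$ gives a total probability of at most $CmL^{3/2}\sqrt\delta\,\mathbb P(\mathcal E_1)$.

Outside the events of Steps 1–3, the individuals of $\omega_j$ occupy distinct vertices.

*Step 4: the remaining particles do not interfere.* Condition on the colors and on $\omega_j=\omega$, where $\omega$ is short. This event says that the edges of $\omega$ are open and that no other hit precedes the last hit of $\omega$. The second requirement is decreasing in the other edges. By Harris' inequality, we may drop it when bounding the expectation of an increasing function of those edges.

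Every explored particle outside $\omega$ is reached from $\omega$ without a further hit. By (5.3) and (5.4), the conditional expected number of births in $Y_j$ among these particles is at most $CL^{3/2}\sqrt\delta$. If there are none, and the individuals of $\omega$ occupy distinct vertices, then all of $\omega$ is real.

To verify (4.3), fix $w\in W^*$, and let $X$ be the sum of $\nu_w$ over the explored births outside $\omega$. Use Lemma 7 for $M_0$ with $\varphi=\nu_w$, $\psi=0$ and $\eta=\varepsilon/8$. By (3.5), $\|\nu_w\|_2\le C\sqrt\delta\,T$. Hence (5.3) shows that, for all $i$,
$$\mu_i\le\mu_\infty:=\sum_{l\ge1}\Big(\frac{1+\eta}{1-\eta}\Big)^lM_0^l\nu_w\le C\delta T.$$

We may therefore take $s=c/(\delta T)$. The extra births at a node of $\omega$, with their descendants, contribute at most $sh\max\mu_\infty$ to the logarithmic moment generating function. A continuation leaving $\omega$ contributes at most $s\max\mu_\infty$. By (5.4), the conditional expectation of $e^{sX}$ is at most $e^{CL}$. Thus $X>\beta/32$ has conditional probability at most
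$$\exp\big(CL-c\beta/(\delta T)\big)\le n^{-2}.$$
Also, $\nu_w(Y_j)\le C\delta TL\le\beta/32$. So (4.3) fails with conditional probability at most $1/n$.

Steps 2–4 together contribute at most $(CmL^{3/2}\sqrt\delta+1/n)\,\mathbb P(\mathcal E_1)$. The prefactor is at most $(\log n)^{-2+o(1)}$, which is $o(\sigma)$. ∎

### 5.3 Lower bounds

Let $B'=(1-\varepsilon)B$. The survival probability $s_x$ of $\mathrm{BP}(B')$ from $x$ is the largest fixed point of the increasing map
$$\Phi(f)_x=1-\big(1-(1-h)f_x\big)\prod_y(1-hb'_{xy}f_y).$$
For $h=1$ and $f=\theta(B')$, we have $\Phi(f)\ge f$. For any $h$ and $f=q(B')$, (2.2) gives
$$1-\Phi(f)_x\le\frac{1-f_x+hf_x}{1+h(B'f)_x}=1-f_x.$$
Thus $s_v\ge\theta_v(B')$ in model (P), and $s_v\ge q_v(B')$ in model (C).

Since clusters are finite, survival forces infinitely many hits. Allowing for a red root,
$$\mathbb P(\mathcal E_m)\ge(1-\varepsilon)s_v.\tag{5.5}$$

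Let $u$ be the probability that $v$ starts an open path of length at least $K$ in model (P), or one reaching time $\lceil e^K\rceil$ in model (C). After a good outcome, the red hits and the trace satisfy the hypotheses of Proposition 10. We use this twice.

First take $j=1$. The first hit is red with probability $\varepsilon$, and a single seed succeeds with probability at least $1-e^{-\sigma}-e^{-2K}\ge\sigma/2$. Lemma 11 gives
$$\sigma\,\mathbb P(\mathcal E_1)\le\frac4\varepsilon\big(u+n^{-\kappa-1}\big).\tag{5.6}$$

Next take $j=m$. The colors of successive hits can be drawn from an i.i.d. sequence independent of $\mathcal E_1$. Fewer than $\varepsilon m/2$ of its first $m$ terms are red with probability at most $e^{-\varepsilon m/8}$. By (5.2), at least $\varepsilon m/2$ seeds succeed with probability at least $1-\varepsilon$. So Lemma 11 yields
$$u\ge(1-\varepsilon)\mathbb P(\mathcal E_m)-\frac{\varepsilon^2\sigma}4\,\mathbb P(\mathcal E_1)-n^{-\kappa-1}.$$

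Substituting (5.5) and (5.6), we obtain
$$(1+\varepsilon)u\ge(1-\varepsilon)^2s_v-2n^{-\kappa-1}.$$
Hence $u\ge(1-3\varepsilon)s_v-n^{-\kappa}$. Replace $\varepsilon$ by $\varepsilon/3$, and use the reduction of Section 4.1, the monotonicity of $\theta$ and $q$ in the network, and self-duality. This proves both lower bounds and completes the proof of Theorem 4. ∎

## References

1. M. Ajtai, J. Komlós, E. Szemerédi. The longest path in a random graph. *Combinatorica* 1 (1981).
2. F. Ball, P. Donnelly. Strong approximations for epidemic models. *Stochastic Process. Appl.* 55 (1995).
3. N. Berger, C. Borgs, J. Chayes, A. Saberi. On the spread of viruses on the internet. *Proc. SODA* (2005).
4. S. Bhamidi, S. Dhara, R. van der Hofstad. Multiscale genesis of a tiny giant for percolation on scale-free random graphs. arXiv:2107.04103.
5. Y. Bilu, N. Linial. Lifts, discrepancy and nearly optimal spectral gap. *Combinatorica* 26 (2006).
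6. B. Bollobás, C. Borgs, J. Chayes, O. Riordan. Percolation on dense graph sequences. *Ann. Probab.* 38 (2010).
7. B. Bollobás, S. Janson, O. Riordan. The phase transition in inhomogeneous random graphs. *Random Structures Algorithms* 31 (2007).
8. M. Bramson, R. Durrett, G. Swindle. Statistical mechanics of crabgrass. *Ann. Probab.* 17 (1989).
9. C. Castellano, R. Pastor-Satorras. Thresholds for epidemic spreading in networks. *Phys. Rev. Lett.* 105 (2010).
10. F. Chung, P. Horn, L. Lu. Percolation in general graphs. *Internet Math.* 6 (2009).
11. F. Chung, L. Lu, V. Vu. Spectra of random graphs with given expected degrees. *Proc. Natl. Acad. Sci. USA* 100 (2003).
12. S. Dhara, R. van der Hofstad, J. S. H. van Leeuwaarden. Critical percolation on scale-free random graphs: New universality class for the configuration model. arXiv:1909.05590.
13. M. Draief, A. Ganesh, L. Massoulié. Thresholds for virus spread on networks. *Ann. Appl. Probab.* 18 (2008).
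14. A. Ganesh, L. Massoulié, D. Towsley. The effect of network topology on the spread of epidemics. *Proc. IEEE INFOCOM* (2005).
15. I. Horváth, D. Keliger. Accuracy criterion for mean field approximations of Markov processes on hypergraphs. *Electron. J. Probab.* (2023).
16. X. Huang, R. Durrett. The contact process on random graphs and Galton–Watson trees. *ALEA* 17 (2020).
17. S. Janson, T. Łuczak, A. Ruciński. *Random Graphs*. Wiley (2000).
18. M. Krivelevich, B. Sudakov. The phase transition in random graphs: a simple proof. *Random Structures Algorithms* 43 (2013).
19. T. M. Liggett. *Stochastic Interacting Systems: Contact, Voter and Exclusion Processes*. Springer (1999).
20. P. Mörters, L. Schätze. Critical percolation on preferential attachment graphs with infinite variance. arXiv:2606.27844.
21. T. Mountford, D. Valesin, Q. Yao. Metastable densities for the contact process on power law random graphs. *Electron. J. Probab.* 18 (2013).
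22. A. Sridhar, S. Kar. Mean-field approximations for stochastic population processes with heterogeneous interactions. *SIAM J. Control Optim.* (2023).
23. P. Van Mieghem, J. Omic, R. Kooij. Virus spread in networks. *IEEE/ACM Trans. Netw.* 17 (2009).
24. Y. Wang, D. Chakrabarti, C. Wang, C. Faloutsos. Epidemic spreading in real networks: an eigenvalue viewpoint. *Proc. SRDS* (2003).

## A Appendix: Proof of Proposition 5

By Theorem 1(i), whp all open paths in $U$ have length $O(\log n)$. Deleting $H$ cuts a path into at most $|H|+1$ such pieces. This proves the first claim.

For the second claim, the direct edges in $\mathcal S$ are independent of all longer links and contribute the factor $\exp(-\sum_{xy\in\mathcal S}b_{xy})$.

Give each walk the product of its entries of $B$ as its weight. All rows of $B$ have bounded Euclidean norm, and the rows indexed by $U$ have norm at most $\sqrt{\delta_n}$. Hence the walks of positive length between two given vertices, with interior in $U$, have total weight $O(1)$. This total is $O(\sqrt{\delta_n})$ if an endpoint lies in $U$. The walks longer than $\ell$ contribute $O((1-\varepsilon)^\ell)$.

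Fix $\ell$, and let $X$ count the open links of length between $2$ and $\ell$ for pairs in $\mathcal S$. Erasing a loop shows that the walks of these lengths that are not self-avoiding have total weight $o(1)$. Every edge involved has $b_{xy}\le\sqrt{\delta_n}$. Therefore
$$\mathbb EX=\sum_{xy\in\mathcal S}(R_{xy}-b_{xy})+O((1-\varepsilon)^\ell)+o(1).$$

Consider two distinct such paths that share an edge. Given the first, the second consists of shared edges and connecting walks, and there are boundedly many choices for the shared edges and their order. At least one connecting walk has an endpoint in $U$. So the sum $\Sigma$, over these pairs, of the probability that both paths are open is $O_\ell(\sqrt{\delta_n})$.

The inequalities of Harris and Janson [17, Section 2.2] state that
$$\prod_{\text{paths}}\big(1-\mathbb P(\text{path is open})\big)\le\mathbb P(X=0)\le e^{-\mathbb EX+\Sigma}.$$
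Each path is open with probability $o(1)$, so $\mathbb P(X=0)=e^{-\mathbb EX}+o(1)$. A link longer than $\ell$ exists with probability $O((1-\varepsilon)^\ell)$. Letting $n\to\infty$ and then $\ell\to\infty$ completes the proof. ∎
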